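\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sym}{sym}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
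\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Power-saving discorrelation with polynomial phases]{Power-saving
discorrelation of automorphic coefficients with polynomial phases over
$\F_q[t]$ and its application to the Sato--Tate law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a large fixed odd $q$, we prove that the coefficients of tamely ramified,
geometrically irreducible cusp forms on $GL_m$ over $\F_q(t)$ are orthogonal,
with a power saving, to all polynomial phases of degree $d$. The same holds
with the M\"obius function inserted, and for sums over primes. Here $m\geq2$
and $d\geq1$ are arbitrary, and the lower bound for $q$ depends only on $m$
and $d$. If the form has a Steinberg component, the bound for polynomials of
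degree $n$ is $(70md)^{3n}q^{5n/6}$, so the exponent of $q$ depends on neither
the rank nor the degree of the phase. As an application, we obtain an
approximate Sato--Tate law for the primes whose coefficients lie on an
arbitrary variety defined by equations of bounded degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda_\pi(n)$ be the Dirichlet coefficients of a unitary cuspidal
representation $\pi$ of $GL_m$ over $\Q$, and let $w(n)$ be a bounded
sequence. We say that the two are orthogonal \emph{with a power saving} if
\[
\sum_{n\leq X}\lambda_\pi(n)w(n)\ll X^{1-\delta}
\]
for some $\delta>0$. The main interest lies in bounds which are uniform over a
family of phases $w$. We recall some landmarks.
\begin{itemize}
\item For $w(n)=e(\alpha n)$, any $\delta<1/2$ is admissible when $m=2$, by
the argument of Wilton \cite{Wi}, and any $\delta<1/4$ when $m=3$, by Miller
\cite{Mi}.
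\item For $w(n)=e(\alpha n^2+\beta n)$ and $m=2$, a power saving is due to
Pitt \cite{Pi}.
\item For $w(n)=e(\alpha n)$ and general $m$, Jiang, L\"u and Wang \cite{JLW}
obtain the bound $X/\log X$.
\item For an arbitrary polynomial nilsequence $w$ and general $m$, He and Wang
\cite{HW} obtain the bound $X/\log X$. Under further assumptions on $\pi$ they
also treat $\mu(n)\lambda_\pi(n)$.
\end{itemize}

The last two results use the method of Montgomery and Vaughan \cite{MV}, which
estimates the contribution of the primes trivially and therefore stops at
$X/\log X$. He and Wang single out a power saving for general $m$ as a hard
problem, even for linear phases.

In this paper we obtain power savings in every rank and every degree for the
corresponding problem over $\F_q(t)$, when $q$ is large but fixed and $\pi$ is
tamely ramified. We prove nothing new over $\Q$.

Throughout, $q$ is a power of an odd prime $p$, and $\psi$ is a nontrivial
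additive character of $\F_q$. Let $\cM_n$ be the set of monic polynomials of
degree $n$ in $\F_q[t]$, and let $\cP_n\subset\cM_n$ be the set of primes. We
identify $t^n+c_1t^{n-1}+\dots+c_n$ with $(c_1,\dots,c_n)\in\A^n$.

\begin{definition}
A \emph{polynomial phase of degree at most $d$} on $\cM_n$ is a function
$f\mapsto\psi(P(f))$, where $P\in\F_q[c_1,\dots,c_n]$ has total degree at most
$d$.
\end{definition}

These functions play the part of nilsequences. Taking the integer part is a
linear operation on $\F_q((1/t))$, so they include both the Weyl phases
$e(\alpha_df^d+\dots+\alpha_1f)$ and bracket phases such as
$e(\beta f\lfloor\alpha f\rfloor)$.

The correlation of polynomial phases with the M\"obius function has been
studied by Bienvenu and L\^e \cite{BL}, Porritt \cite{Po} and Meilin
\cite{Me}. Mili\'cevi\'c and Ran\dj elovi\'c \cite{MR} proved a power saving
over $\F_p[t]$ for $p>d$, which is a strong analogue of the theorem of Green
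and Tao \cite{GT}. For linear phases the Riemann hypothesis suffices, and that
argument extends to automorphic coefficients. In higher degree one uses
Vaughan's identity. For $\mu\lambda_\pi$ the resulting Type I sums are
themselves sums of $\lambda_\pi$ against polynomial phases, so the argument
becomes circular. To our knowledge, no power saving was available for general
$m$ and $d$.

Let $\pi$ be a unitary cuspidal representation of $GL_m$ over $\F_q(t)$, with
$m\geq2$. We write the finite part of its $L$-function as
\[
\sum_{f\text{ monic}}\lambda_\pi(f)T^{\deg f}
=\prod_\pp\prod_{l=1}^m\bigl(1-\alpha_l(\pp)T^{\deg\pp}\bigr)^{-1},
\]
where $\lambda_\pi$ is the multiplicative function given by the Euler factors.
Lafforgue \cite{La} attaches to $\pi$ an irreducible lisse $\ell$-adic sheaf
$E$ of rank $m$ on an open subset of $\PP^1$. Let $\mathcal A_m$ be the class
of those $\pi$ which have the following two properties.
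\begin{enumerate}
\item (Tameness). $E$ is tamely ramified at every place, including $\infty$.
\item (Geometric irreducibility). $E$ stays irreducible over $\overline\F_q$.
\end{enumerate}
No bound is imposed on the conductor.

\begin{theorem}\label{general}
Let $\pi\in\mathcal A_m$ and $d\geq1$, and put
\[
\delta=\frac{\log m}{8\log(70md)}.
\]
Then, for every $n\geq1$ and every $P$ of degree at most $d$, each of the sums
\begin{equation}\label{sums}
\sum_{f\in\cM_n}\lambda_\pi(f)\psi(P(f)),\quad
\sum_{f\in\cM_n}\mu(f)\lambda_\pi(f)\psi(P(f)),\quad
\sum_{\pp\in\cP_n}\lambda_\pi(\pp)\psi(P(\pp))
\end{equation}
is $\ll_{\pi,d}(70md)^{3n}q^{(1-\delta)n}$.
\end{theorem}

This is a power saving as soon as $q>(70md)^{3/\delta}$. The exponent $\delta$
decays only like $1/\log d$, whereas Vinogradov's method for ordinary Weyl
sums gives a saving of order $1/d^2$. For a large class of forms it does not
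decay at all.

Let $r(\pi)$ be the largest size of a Jordan block of an element of an inertia
group acting on $E$. Thus $r(\pi)\geq2$ exactly when $E$ has infinite local
monodromy at some place. If some local component of $\pi$ is a twist of the
Steinberg representation, then $r(\pi)=m$ and property (2) is automatic.

\begin{theorem}\label{main}
Let $\pi\in\mathcal A_m$ and suppose that $r=r(\pi)\geq2$. Then Theorem
\ref{general} holds with
\[
\delta=\frac{r-1}{4r-2}\geq\frac16.
\]
In particular, the three sums \eqref{sums} are
\[
\ll_{\pi,d}(70md)^{3n}q^{5n/6},
\]
which is a power saving whenever $q>(70md)^{18}$.
\end{theorem}

\begin{remark}
We assume nothing about the rank or the singularities of $P$, and $d$ may
exceed $p$. Tameness and the oddness of $q$ are used only to bound Betti
numbers. We do not know whether the exponent $5/6$ is best possible.
\end{remark}

\subsection*{Frobenius angles of primes on a variety}

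Suppose that $p\geq5$, and let $A$ be an elliptic curve over $\F_q(t)$ with
nonconstant $j$-invariant. At a prime $\pp$ of good reduction, write the trace
of Frobenius as $2q^{(\deg\pp)/2}\cos\theta_\pp$ with $\theta_\pp\in[0,\pi]$.
Put $\mu_{ST}=\frac2\pi\sin^2\theta\,d\theta$. Our last result says that
algebraic conditions of bounded degree on the coefficients of $\pp$ reveal
almost nothing about $\theta_\pp$.

\begin{theorem}\label{satotate}
Let $V\subset\A^n$ be defined over $\F_q$ by any number of equations of degree
at most $d$. Let $\cP_V$ be the set of $\pp\in\cP_n\cap V(\F_q)$ at which $A$
has good reduction. For every interval $I\subset[0,\pi]$,
\[
\#\{\pp\in\cP_V:\theta_\pp\in I\}
=\bigl(\mu_{ST}(I)+O(dq^{-1/36})\bigr)\,\#\cP_V
+O_{A,d}\bigl(q^{11n/12}\bigr).
\]
The first implied constant is absolute.
\end{theorem}

\begin{remark}
The term $O(dq^{-1/36})$ does not tend to zero with $n$. It appears because,
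for a fixed $q$, Theorem \ref{main} is nontrivial only for finitely many
symmetric powers of $A$.
\end{remark}

\section{Preliminaries and Outline of the Proof}

\subsection{Preliminaries}

Put $k=\overline\F_q$. Fix a prime $\ell\ne p$ and identify $\Ql$ with
$\mathbb C$. Cohomology is always geometric, and $\chi_c$ is the compactly
supported Euler characteristic. For a function $P$, we write $\cL_P$ for the
Artin--Schreier sheaf attached to $\psi(P)$.

We use the trace formula, Poincar\'e duality, the base change theorems, and
Artin's theorem that a constructible sheaf on an affine variety has no
cohomology above the dimension of the variety. We also use Deligne's theorem
\cite[3.3.1]{De2}: the functor $R^af_!$ takes mixed sheaves of weights
$\leq w$ to mixed sheaves of weights $\leq w+a$.

Twisting $\pi$ by $\zeta^{\deg}$ with $|\zeta|=1$ multiplies each sum in
\eqref{sums} by $\zeta^n$. So we may assume that the central character has
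finite order. Let $N$ be the product of the finite primes at which $\pi$
ramifies, and put
\[
s=\deg N,\qquad U=\operatorname{Spec}\F_q[t,1/N].
\]

\begin{proposition}[Lafforgue {\cite[VI.9, VI.10, VII.5, VII.6]{La}}]\label{laf}
The sheaf $E$ is lisse on $U$, and its Frobenius eigenvalues at $\pp\nmid N$
are the $\alpha_l(\pp)$. These are algebraic numbers all of whose conjugates
have modulus $1$, and their $p$-adic valuations are $O_\pi(\deg\pp)$. For
$\pp\mid N$ one has $|\alpha_l(\pp)|\leq1$.
\end{proposition}

The next three results will give our bound for Betti numbers. The first is the
dual form of Deligne's weak Lefschetz theorem.

\begin{proposition}[{\cite[Corollary 3.4.1]{Ka1}}]\label{weak}
Let $K$ be a perverse sheaf on an affine open subset $W$ of an affine space
over $k$, and let $H$ be a general affine hyperplane. Then
$K'=K|_{W\cap H}[-1]$ is perverse, and
\[
\dim H^a_c(W,K)\leq\dim H_c^{a-1}(W\cap H,K')\qquad(a\geq1).
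\]
\end{proposition}

\begin{proposition}[Deligne; see {\cite[\S2]{Il}, \cite[Proposition 0.2]{SY}}]\label{wild}
Let $V$ be a connected normal variety over $k$, with a normal compactification
$\overline V$. Let $\cG$ and $\cG'$ be lisse sheaves on $V$, and view their
reductions modulo $\ell$ as representations of the group of a single finite
Galois \'etale cover. Suppose that every element of $p$-power order in an
inertia group above a point of $\overline V$ has the same characteristic
polynomial in both representations. Then $\chi_c(V,\cG)=\chi_c(V,\cG')$.
\end{proposition}

\begin{proposition}[Wan--Zhang {\cite[\S1.3]{WZ}}]\label{wz}
Let $V\subset\A^e_k$ be defined by any number of equations of degree at most
$D$, and let $Q$ be a polynomial of degree at most $D$. Then
\[
\sum_a\dim H^a_c(V,\cL_Q)\leq3^{e+1}\binom{2e+1}{e+1}(2D+1)^e
\leq3(24D+12)^e.
\]
\end{proposition}

\subsection{Motivation and outline of the argument}

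For a large fixed $q$, a power saving follows from two geometric facts: an
exponential bound for Betti numbers, and the vanishing of cohomology in a range
of top degrees whose length is proportional to $n$. We take this framework
from Sawin \cite{Sa1,Sa2}, together with the use of exterior powers of
permutation representations to detect primes. Related vanishing theorems are
due to Sawin and Shusterman \cite{SS}, Ellenberg and Shusterman \cite{ES}, and
Ma \cite{Ma}. Our difficulty is that $P$ is arbitrary, so that we know nothing
about the singularities of $\cL_P$ at infinity.

We avoid studying these singularities. Write $f=gh$ with $\deg h=j$, and
consider
\begin{equation}\label{inner}
g\longmapsto\sum_{h\in\cM_j}\lambda_\pi(h)\psi(P(gh)).
\end{equation}
By a Lefschetz argument in the roots of $f$, we show that cohomology in degree
$2n-c$ can exist only if, for some $j\leq c$, the sheaf behind \eqref{inner}
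contains the sheaf behind $\overline{\lambda_\pi(g)}$. If $j$ is small, the
former is too small for this, and we measure size in two ways.

The ranks of the two sheaves are at most $O((69md)^{3j})$ and exactly
$m^{n-j}$. Comparing them gives Theorem \ref{general}. Next, suppose that the
$p$-adic slopes of $E$ span an interval of length $\sigma$. The slopes of the
two sheaves then span intervals of length at most $j(\sigma+1)$ and exactly
$(n-j)\sigma$. The phase takes roots of unity as values, so it plays no role
in this second comparison, which gives Theorem \ref{main}.

Section \ref{reduce} passes from sums to cohomology. Section \ref{bettisec}
bounds the Betti numbers, and Section \ref{vanishsec} proves the vanishing.
The theorems are deduced in Section \ref{proofs}.

\section{Reducing to Cohomology}\label{reduce}

Let $\lambda^*(f)=\lambda_\pi(f)1_{(f,N)=1}$, and let $\mu^*$ be the Dirichlet
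inverse of $\lambda^*$. For $0\leq b\leq n$ put
\[
T_{n,b}(P)=\sum_{f_1\in\cM_{n-b}}\ \sum_{f_2\in\cM_b}
\lambda^*(f_1)\mu^*(f_2)\psi(P(f_1f_2)).
\]

\begin{lemma}\label{elementary}
Let $R\geq4m\sqrt q$. Suppose that $T_{n,b}(P)\ll_{\pi,d}R^n$ for all
$0\leq b\leq n$ and all $P$ of degree at most $d$. Then the sums \eqref{sums}
are $\ll_{\pi,d}nR^n$.
\end{lemma}

\begin{proof}
Write $\lambda_\pi=\lambda^**\beta_1$ and $\mu\lambda_\pi=\mu^**\beta_2$. The
functions $\beta_1,\beta_2$ are multiplicative. On powers of a prime
$\pp\mid N$ they agree with $\lambda_\pi$ and $\mu\lambda_\pi$ respectively.
For $\pp\nmid N$ and $e\geq1$ we have
\[
\beta_1(\pp^e)=0,\qquad
\beta_2(\pp^e)=\lambda_\pi(\pp^e)-\lambda_\pi(\pp)\lambda_\pi(\pp^{e-1}).
\]
Since $|\lambda_\pi(\pp^e)|\leq m^e$, both functions satisfy
$|\beta(h)|\leq(2m)^{\deg h}$. Both are supported on polynomials
$h=h_0h_1^2h_2^3$ with $h_0\mid N$, and at most $2^s(e+1)q^{e/2}$ of these
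have degree $e$. For fixed $h$, the polynomial $f\mapsto P(hf)$ has degree at
most $d$. Hence the first two sums are
\[
\ll_{\pi,d}\sum_{e=0}^n(e+1)(2m\sqrt q)^eR^{n-e}\ll R^n.
\]

The convolution of $\deg(f)\lambda^*(f)$ with $\mu^*$ is supported on prime
powers $\pp^e$ with $\pp\nmid N$, where it equals
$(\deg\pp)\sum_l\alpha_l(\pp)^e$. Therefore
\[
n\sum_{\pp\in\cP_n,\ \pp\nmid N}\lambda_\pi(\pp)\psi(P(\pp))
=\sum_{b=0}^n(n-b)T_{n,b}(P)+O(mnq^{n/2}),
\]
which bounds the third sum.
\end{proof}

Let $U^{(n)}\subset\A^n$ be the affine open set of monic polynomials prime to
$N$. The map
\[
\sym:U^n\to U^{(n)},\qquad x\mapsto f_x=\prod_{l=1}^n(t-x_l),
\]
is the quotient by the symmetric group $\Sy_n$. This group acts on
$E^{\boxtimes n}$ by permuting the factors. Put
\[
M_{n,b}={\textstyle\bigwedge^b}\bigl(\Ql^{\,n}\bigr)
=\Ind_{\Sy_{n-b}\times\Sy_b}^{\Sy_n}(1\otimes\sgn),\qquad
\cK_{n,b}(E)=\Hom_{\Sy_n}(M_{n,b},\sym_*E^{\boxtimes n}).
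\]
Let $\cF=E^{\boxtimes n}\otimes\cL_{P(f_x)}$. This is an $\Sy_n$-equivariant
lisse sheaf on $U^n$, pure of weight $0$. By the projection formula,
\begin{equation}\label{H}
H^a_{n,b}(P):=H^a_c\bigl(U^{(n)},\cK_{n,b}(E)\otimes\cL_P\bigr)
=\Hom_{\Sy_n}\bigl(M_{n,b},H^a_c(U^n,\cF)\bigr).
\end{equation}

\begin{lemma}\label{trace}
We have $|T_{n,b}(P)|\leq\sum_aq^{a/2}\dim H^a_{n,b}(P)$.
\end{lemma}

\begin{proof}
At $f=\prod_x(t-x)^{e_x}$, the stalk of $\cK_{n,0}(E)$ is
$\bigotimes_x\Sym^{e_x}E_x$. So its trace function is $\lambda^*$. The stalk
of $\cK_{n,n}(E)$ is $\bigotimes_x\bigwedge^{e_x}E_x$, with Frobenius twisted
by the sign of the permutation that it induces on the $n$ roots. A prime power
$\pp^e\,\|\,f$ contributes
\[
(-1)^{e(\deg\pp-1)}
\operatorname{tr}\bigl(\mathrm{Frob}_\pp,{\textstyle\bigwedge^e}E\bigr)
=(-1)^{e\deg\pp}\mu^*(\pp^e),
\]
so the trace function is $(-1)^n\mu^*$.

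In general, $\cK_{n,b}(E)$ is the direct image of
$\cK_{n-b,0}(E)\boxtimes\cK_{b,b}(E)$ under multiplication of polynomials.
Hence $(-1)^bT_{n,b}(P)$ is the alternating sum of the traces of Frobenius on
the spaces $H^a_{n,b}(P)$. The space of degree $a$ has weights at most $a$.
\end{proof}

\section{Applying the Approach of Katz}\label{bettisec}

Put $B=(69md)^3$. The aim of this section is the following bound.

\begin{proposition}\label{betti}
There is $C_0=C_0(m,d,s)\geq1$ such that
\[
\sum_a\dim H^a_{n,b}(P)\leq C_0B^n
\]
for all $0\leq b\leq n$ and all $P\in k[c_1,\dots,c_n]$ of degree at most $d$.
\end{proposition}

As in Katz \cite{Ka2}, we derive it from bounds for the Euler characteristics
of linear sections. We work over $k$ and assume $n\geq1$, the case $n=0$ being
trivial. First we replace $E$ by a constant sheaf.

\begin{lemma}\label{constant}
For every locally closed $V\subset U^{(n)}$,
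\[
\chi_c\bigl(V,\cK_{n,b}(E)\otimes\cL_P\bigr)
=\chi_c\bigl(V,\cK_{n,b}(\Ql^{\,m})\otimes\cL_P\bigr).
\]
\end{lemma}

\begin{proof}
By additivity we may assume that $V$ lies in the stratum of polynomials with
root multiplicities $e_1,\dots,e_c$. Let $C\subset U^c$ be the set of tuples
with distinct entries, and let $\Sigma\subset\Sy_c$ be the stabiliser of
$(e_1,\dots,e_c)$. The map $x\mapsto\prod_l(t-x_l)^{e_l}$ from $C/\Sigma$ to
the stratum is finite and bijective on geometric points, so it is a universal
homeomorphism. We may therefore regard $V$ as a subvariety of $C/\Sigma$.
Subdividing further, we assume that $V$ is normal and connected.

Choose a lattice $\Lambda$ in a fibre of $E$ which is stable under monodromy.
Let $G$ be the finite image of $\pi_1(U)$ acting on the reduction of
$\Lambda$. Let $Y\to U$ be the corresponding $G$-cover, and let $\overline Y$
be its smooth completion. As $E$ is tame, the stabiliser in $G$ of each point
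of $\overline Y$ has order prime to $p$. Put $H=G^c\rtimes\Sigma$. Then $Y^c$
restricts to an $H$-torsor over $C/\Sigma$, and
$\overline Y^c/H=(\PP^1)^c/\Sigma$.

On $C/\Sigma$ the sheaf $\cK_{n,b}(E)$ is lisse, with stalks
\[
\Hom_{\Sy_{e_1}\times\dots\times\Sy_{e_c}}
\Bigl(M_{n,b},\bigotimes_lE_{x_l}^{\otimes e_l}\Bigr).
\]
The same formula with $\Lambda$ and $\bigwedge^b\mathbb Z^n$ defines a
saturated sublattice of $\Hom(\bigwedge^b\mathbb Z^n,\Lambda^{\otimes n})$.
Its reduction is therefore a representation $W$ of $H$. The reduction of
$\cK_{n,b}(\Ql^{\,m})$ is the same space $W$, on which $(g,\varsigma)\in H$
now acts as $(1,\varsigma)$.

Let $\overline V$ be the normalisation of the closure of $V$ in
$\overline Y^c/H$. An inertia element of $p$-power order above a point of
$\overline V$ gives an element $(g,\varsigma)\in H$ of $p$-power order which
fixes a point $y\in\overline Y^c$. Suppose that $l$ lies on a cycle of
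$\varsigma$ of length $e$. Then $(g,\varsigma)^e$ acts on the $l$-th factor by
the product of the entries of $g$ around that cycle. This product has
$p$-power order and fixes $y_l$, so it is trivial.

Since all its cycle products are trivial, $(g,\varsigma)$ is conjugate to
$(1,\varsigma)$ under $G^c$. The two actions on $W$ thus have the same
characteristic polynomial at this element, and this remains true after
tensoring with $\cL_P$. Proposition \ref{wild} completes the proof.
\end{proof}

\begin{lemma}\label{euler}
For every affine subspace $L\subset\A^n$,
\[
\bigl|\chi_c\bigl(L\cap U^{(n)},\cK_{n,b}(E)\otimes\cL_P\bigr)\bigr|
\leq3(n+1)^{2m}(54md)^{3n+2ms}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{constant} we may take $E=\Ql^{\,m}$. Then $E^{\otimes n}$ is a
permutation representation of $\Sy_{n-b}\times\Sy_b$. Its orbits are indexed
by the tuples of nonnegative integers with
\[
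n_1+\dots+n_m=n-b,\qquad n_{m+1}+\dots+n_{2m}=b,
\]
and the stabilisers are the groups $\prod_l\Sy_{n_l}$. The invariant part of
$\sym_*\Ql$ is constant. The sign part is a rank one sheaf of order at most
$2$ on the squarefree locus, extended by zero. Since $p$ is odd, Proposition
\ref{wild} lets us discard twists of order $2$ in Euler characteristics.

Hence our Euler characteristic is a sum of at most $(n+1)^{2m}$ terms
$\chi_c(Z,\cL_{P(g_1\cdots g_{2m})})$. Here $Z$ is the variety of tuples of
monic polynomials $g_l$ of degree $n_l$, all prime to $N$, such that $g_l$ is
squarefree for $l>m$ and $g_1\cdots g_{2m}\in L$.

Discriminants have unbounded degree, so we describe $Z$ by B\'ezout
identities instead. Put $h_l=N$ for $l\leq m$ and $h_l=Ng_l'$ for $l>m$. When
$n_l\geq1$, the open condition on $g_l$ says that $h_l$ is invertible modulo
$g_l$. This holds if and only if
\[
v_lg_l+w_lh_l=1,\qquad\deg v_l<n_l+s,\quad\deg w_l<n_l,
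\]
has a solution, and the solution is then unique. The same is true over any
$k$-algebra. These equations have degree at most $2$ in the coefficients of
$g_l,v_l,w_l$.

So $Z$ is a closed subvariety of an affine space of dimension at most
$3n+2ms$, defined by equations of degree at most $2m$. The phase has degree at
most $D=2md$. Now apply Proposition \ref{wz}, noting that $24D+12\leq54md$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{betti}]
The complex $K=\cK_{n,b}(E)\otimes\cL_P[n]$ is a direct summand of
$\sym_*\cF[n]$. As $\sym$ is finite, $K$ is perverse. Let $\beta(K)$ be the
sum of its compactly supported Betti numbers. A perverse sheaf on an affine
variety has $H^a_c=0$ for $a<0$. With the notation of Proposition \ref{weak},
we get
\[
\beta(K)\leq|\chi_c(K)|+2\sum_{a\geq1}\dim H^a_c(K)
\leq|\chi_c(K)|+2\beta(K').
\]
We repeat this until the linear section is a point. By Lemma \ref{euler},
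\[
\beta(K)\leq2^{n+1}\cdot3(n+1)^{2m}(54md)^{3n+2ms}.
\]
This suffices, because $2\cdot54^3<69^3$.
\end{proof}

\section{Vanishing of Cohomology in High Degrees}\label{vanishsec}

For $i+j=n$, let $\mathrm{pr}:U^i\times U^j\to U^i$ be the projection, and put
\[
\cH^a_j=R^a\mathrm{pr}_!\bigl((\Ql\boxtimes E^{\boxtimes j})
\otimes\cL_{P(f_x)}\bigr).
\]
This is a constructible sheaf on $U^i$ with an action of $\Sy_j$, and it is
the geometric form of \eqref{inner}. By a \emph{generic constituent} of a
sheaf on $U^i$ we mean a composition factor of its geometric generic stalk,
under the absolute Galois group of $k(U^i)$. Since $E$ is geometrically
irreducible, the generic stalk of $E^{\boxtimes i}$ is irreducible.

\begin{proposition}\label{key}
Let $0\leq c<n$, and let $\tau$ be an irreducible representation of $\Sy_n$
which occurs in $H_c^{2n-c}(U^n,\cF)$. Then there are integers $j\leq c$ and
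$a$, and an irreducible representation $\rho$ of $\Sy_j$ occurring in
$\tau|_{\Sy_j}$, such that $(E^\vee)^{\boxtimes(n-j)}$ is a generic
constituent of $\Hom_{\Sy_j}(\rho,\cH^a_j)$.
\end{proposition}

\begin{proof}
Let $\jmath$ be the inclusion of $U^n$ in $X=(\PP^1)^n$, and put
$K=R\jmath_*\cF^\vee$. Representations of symmetric groups are self-dual, so
by Poincar\'e duality $\tau$ occurs in $H^c(U^n,\cF^\vee)=H^c(X,K)$.

\emph{Step 1: generic slices.}
Let $u_1,\dots,u_n$ be indeterminates and let $\Omega$ be a separable closure
of $k(u)$. We extend scalars to $\Omega$, which does not change cohomology.
For $I\subset\{1,\dots,n\}$ put
\[
D_I=\{x\in X:x_l=u_l\text{ for }l\in I\},\qquad
D_I^\circ=\{x\in D_I:x_l\ne u_l\text{ for }l\notin I\},
\]
and let $\jmath_I$ be the inclusion of $U_I=D_I\cap U^n$ in $D_I$. The sets
$D_I^\circ$ are affine spaces of dimension $n-|I|$, and they stratify $X$.

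The slice $D_I$ is the fibre of $X_k\to(\PP^1_k)^I$ over the $\Omega$-valued
point $u_I=(u_l)_{l\in I}$. This point is generic, and $\Omega$ is separable
over $k(u_I)$. Smooth base change and passage to the limit therefore give
\begin{equation}\label{basechange}
K|_{D_I}=R\jmath_{I*}(\cF^\vee|_{U_I}).
\end{equation}
Consequently $H^c_c(D_I^\circ,K)$ is dual to
$H^{2(n-|I|)-c}(D_I^\circ,\jmath_{I!}\cF)$. By Artin's theorem it vanishes
when $c<n-|I|$.

Let $Z=\bigcup_{|I|=n-c}D_I$. The complement of $Z$ is the union of the strata
with $c<n-|I|$. Thus $H^c_c(X\setminus Z,K)=0$, and restriction is injective:
\begin{equation}\label{inject}
H^c(X,K)\hookrightarrow H^c(Z,K).
\end{equation}
By \eqref{basechange}, the spectral sequence of the closed cover of $Z$ by the
$D_I$ is
\begin{equation}\label{spectral}
E_1^{e,e'}=\bigoplus_{(I_0,\dots,I_e)}
H^{e'}(U_{I_0\cup\dots\cup I_e},\cF^\vee)\ \Longrightarrow\ H^{e+e'}(Z,K).
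\end{equation}
The sum runs over ordered tuples of sets of size $n-c$.

\emph{Step 2: the Galois action.}
Let $\Gamma=\Gal(\Omega/k(u)^{\Sy_n})$. It surjects onto $\Sy_n$, with kernel
$\Gamma_0=\Gal(\Omega/k(u))$. Let $\Gamma$ act on
$X_k\times\operatorname{Spec}\Omega$ through both factors, permuting the $x_l$
as it permutes the $u_l$. This action preserves $K$ and permutes the $D_I$. So
\eqref{inject} and \eqref{spectral} are $\Gamma$-equivariant. Since $K$ is
defined over $k$, the action on $H^c(X,K)$ factors through the usual action of
$\Sy_n$.

It follows that $\tau$ is a composition factor of some $E_1^{e,e'}$. Decompose
this term into orbits of tuples. We find a tuple, with union $J$ and
stabiliser $\Gamma'\supset\Gamma_0$, and an irreducible $\Gamma'$-subquotient
$W$ of $H^{e'}(U_J,\cF^\vee)$, such that $\tau$ is a composition factor of
$\Ind_{\Gamma'}^\Gamma W$. Put $j=n-|J|$, so that $j\leq c$.

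By Clifford's theorem, the restriction of $\Ind_{\Gamma'}^\Gamma W$ to
$\Gamma_0$ is a direct sum of $\Gamma$-conjugates of one irreducible
representation. One of these is trivial, because $\Gamma_0$ acts trivially on
$\tau$. Hence $\Gamma_0$ acts trivially on $W$. Frobenius reciprocity for
finite groups now shows that $W$ occurs in $\tau|_{\Gamma'}$.

\emph{Step 3: identifying the constituent.}
After renumbering, $J=\{1,\dots,i\}$ with $i=n-j$. Let $\Gamma_J\subset\Gamma'$
be the subgroup fixing each of $u_1,\dots,u_i$, and let $G_J$ be the absolute
Galois group of $k(u_J)$. The sheaf $\cF|_{U_J}$ is defined over $k(u_J)$.
Therefore $\Gamma_J$ acts on the cohomology of $U_J$ through the natural map
$\Gamma_J\to G_J\times\Sy_j$. Since $k(u)/k(u_J)$ is purely transcendental,
the image of $\Gamma_0$ is $G_J\times\{1\}$. In particular this map is
surjective.

So $W$ is a $(G_J\times\Sy_j)$-subquotient on which $G_J$ acts trivially.
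Choose an irreducible $\rho\subset W|_{\Sy_j}$; it occurs in $\tau|_{\Sy_j}$.
Put $a=2j-e'$. By Poincar\'e duality on $U_J$, the $G_J$-module
\[
\Hom_{\Sy_j}\bigl(\rho,H^a_c(U_J,\cF)\bigr)
=(E^{\boxtimes i})_{u_J}\otimes\Hom_{\Sy_j}(\rho,\cH^a_j)_{u_J}
\]
has a trivial composition factor. In characteristic zero, a tensor product of
two irreducible representations is semisimple by Chevalley's theorem. It thus
has a trivial composition factor only if the two are dual. As
$(E^{\boxtimes i})_{u_J}$ is irreducible, the proposition follows.
\end{proof}

\subsection{When $\pi$ is arbitrary}

\begin{lemma}\label{rank}
Let $\delta$ be as in Theorem \ref{general}. If $H^{2n-c}_{n,b}(P)\neq0$, then
$c\geq2\delta n-\log C_0$.
\end{lemma}

\begin{proof}
We may assume that $c<n$. By \eqref{H}, some irreducible
$\tau\subset M_{n,b}$ occurs in $H_c^{2n-c}(U^n,\cF)$. Take $j,a,\rho$ from
Proposition \ref{key}. The restriction of $M_{n,b}$ to $\Sy_j$ is
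$\bigwedge^b(\Ql^{\,j}\oplus\Ql^{\,n-j})$, with trivial action on the second
summand. So $\rho$ occurs in $M_{j,b'}$ for some $b'$.

The stalk of $\Hom_{\Sy_j}(M_{j,b'},\cH^a_j)$ at $y\in U^{n-j}(k)$ is
$H^a_{j,b'}(P_y)$, where $P_y(h)=P(f_yh)$ has degree at most $d$. By
Proposition \ref{betti}, the generic rank of $\Hom_{\Sy_j}(\rho,\cH_j^a)$ is
thus at most $C_0B^j$. Hence $m^{n-j}\leq C_0B^j$, and so
\[
m^n\leq C_0(mB)^j\leq C_0(70md)^{4c}.
\]
Taking logarithms gives the claim.
\end{proof}

\subsection{When $\pi$ has infinite local monodromy}

Fix a valuation $\nu$ on $\overline\Q\subset\mathbb C$ with $\nu(q)=1$, and put
$\bar\nu(\gamma)=\nu(\bar\gamma)$. If $\gamma$ is an eigenvalue of the
Frobenius of $\F_{q^e}$, we call $\nu(\gamma)/e$ its \emph{slope} and
$\bar\nu(\gamma)/e$ its \emph{conjugate slope}. For a Weil number, these add
up to the weight. The slopes of a sheaf are those of its stalks at closed
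points. The next lemma is a form of Deligne's integrality theorem \cite{De1}.
We include the proof because we need it for a single valuation.

\begin{lemma}\label{integral}
Let $C$ be a smooth affine curve over a finite extension $\F_{q^e}$ of $\F_q$.
Let $\cG$ be a mixed constructible sheaf on $C$ with slopes in
$[\alpha,\beta]$. Then $H^*_c(C,\cG)$ has slopes in $[\alpha,\beta+1]$. The
same statement holds for conjugate slopes.
\end{lemma}

\begin{proof}
The claim is clear for sheaves with finite support, and it is stable under
extensions. After shrinking $C$ and enlarging the base field, we may therefore
assume that $C$ is geometrically connected and that $\cG$ is lisse,
geometrically irreducible and pure of some weight $w$. Then $H^0_c=0$. Also
$H^2_c=0$ unless $\cG$ is geometrically constant, in which case the slope of
$H^2_c$ lies in $[\alpha+1,\beta+1]$.

The Euler product shows that the coefficients of $T^h$ in $L(T,\cG)$ and in
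$1/L(T,\cG)$ have valuation at least $he\alpha$. So $L(T,\cG)$ has no zero or
pole in the disc $\nu(T)>-e\alpha$. The factor coming from $H^2_c$ has no zero
there either. By the trace formula, the slopes of $H^1_c$ are at least
$\alpha$.

The conjugate slopes of $\cG$ are at least $w-\beta$. By the same argument, so
are those of $H^1_c$. Since $H^1_c$ has weights at most $w+1$, its slopes are
at most $\beta+1$. For the last statement, exchange $\nu$ and $\bar\nu$.
\end{proof}

Let $[\alpha_0,\beta_0]$ be the smallest closed interval containing the slopes
of $E$. It is bounded, by Proposition \ref{laf}. Put
$\sigma=\beta_0-\alpha_0$. As $E$ has weight $0$, its conjugate slopes are the
negatives of its slopes.

\begin{lemma}\label{spread}
The interval $[\alpha_0,\beta_0]$ is unchanged if finitely many points are
removed from $U$. Moreover $\sigma\geq r(\pi)-1$.
\end{lemma}

\begin{proof}
Let $U'\subset U$ be open and dense. Since $H^0_c(U,E)=0$, the stalks of $E$
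at the removed points inject into $H^1_c(U',E)$. By Lemma \ref{integral},
their slopes are no smaller than the infimum of the slopes on $U'$. The same
holds for conjugate slopes, which proves the first claim.

For the second, we may assume that $r=r(\pi)\geq2$. Choose a finite \'etale
cover $C\to U$ on which $E$ has unipotent local monodromy. At some boundary
point $x$ of $C$ there is a Jordan block of size $r$. By \cite[1.8.4]{De2},
the $h$-th graded piece of the monodromy filtration at $x$ has weight $h$. So
the space $E^{I_x}$ of inertia invariants has a Frobenius eigenvalue of weight
$1-r$.

Consider the exact sequence
\[
H^0(C,E)\longrightarrow\bigoplus_xE^{I_x}\longrightarrow H^1_c(C,E).
\]
The first term has weight $0$, so this eigenvalue occurs in $H^1_c(C,E)$. By
Lemma \ref{integral}, its slope is at least $\alpha_0$ and its conjugate slope
is at least $-\beta_0$. Adding these gives $1-r\geq-\sigma$.
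\end{proof}

\begin{lemma}\label{slope}
Let $r=r(\pi)$. If $H_c^{2n-c}(U^n,\cF)\neq0$, then
$c\geq\frac{r-1}{2r-1}\,n$.
\end{lemma}

\begin{proof}
We may assume that $c<n$. By Proposition \ref{key}, there are $j\leq c$ and
$a$ such that $(E^\vee)^{\boxtimes i}$ is a generic constituent of
$\cH=\cH^a_j$, where $i=n-j$.

The Frobenius eigenvalues of $\cL_P$ are roots of unity. So the sheaf whose
direct image defines $\cH$ has slopes in $[j\alpha_0,j\beta_0]$. We project
away the last $j$ coordinates one at a time. Proper base change, Lemma
\ref{integral} and the Leray spectral sequence show that
\begin{equation}\label{upper}
\cH\text{ has slopes in }[j\alpha_0,\ j\beta_0+j].
\end{equation}

Let $W\subset U^i$ be a dense open set, defined over $\F_q$, on which $\cH$ is
lisse. Let $\cH'$ be the semisimplification of $\cH|_W$. It is also
geometrically semisimple, so the space of geometric homomorphisms
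$(E^\vee)^{\boxtimes i}\to\cH'$ is nonzero. A Frobenius eigenvector in this
space gives an embedding
\[
(E^\vee)^{\boxtimes i}\otimes\gamma^{\deg}\hookrightarrow\cH'
\]
over $\F_q$, for some scalar $\gamma$. The twist shifts all slopes by the same
amount. By \eqref{upper}, the slopes of $E^{\boxtimes i}$ on $W$ therefore lie
in an interval of length $j(\sigma+1)$.

Now let $\varepsilon>0$. By Lemma \ref{spread}, the set of points of $U(k)$ at
which $E$ has a slope below $\alpha_0+\varepsilon$ is infinite. Its $i$-th
Cartesian power is Zariski dense, so it meets $W$. Hence $E^{\boxtimes i}$ has
a slope below $i(\alpha_0+\varepsilon)$ on $W$. In the same way it has a slope
above $i(\beta_0-\varepsilon)$. Letting $\varepsilon\to0$, we obtain
$(n-j)\sigma\leq j(\sigma+1)$. Thus
\[
c\geq j\geq\frac{\sigma}{2\sigma+1}\,n\geq\frac{r-1}{2r-1}\,n,
\]
where the last step uses Lemma \ref{spread} again.
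\end{proof}

\section{Proof of Theorems \ref{general}, \ref{main} and \ref{satotate}}\label{proofs}

\begin{proof}[Proof of Theorems \ref{general} and \ref{main}]
Let $\delta$ be the exponent in the theorem under consideration. By Lemma
\ref{rank} in the first case, and by \eqref{H} and Lemma \ref{slope} in the
second,
\[
H^a_{n,b}(P)=0\qquad\text{for }a>2(1-\delta)n+\log C_0.
\]
Lemma \ref{trace} and Proposition \ref{betti} give
\[
T_{n,b}(P)\ll_{\pi,d}\bigl(Bq^{1-\delta}\bigr)^n.
\]
Since $\delta<1/2$, we may apply Lemma \ref{elementary} with
$R=Bq^{1-\delta}$. Both theorems follow, because $nB^n\ll(70md)^{3n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{satotate}]
Let $E_A$ be the rank two sheaf given by the first cohomology of the fibres of
$A$, normalised to have weight $0$. It is tame because $p\geq5$, and its
geometric monodromy group is $SL_2$ \cite[3.5.5]{De2}. At a pole of the
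$j$-invariant, its local monodromy has a Jordan block of size $2$. So for
$h\geq1$ the sheaf $\Sym^hE_A$ corresponds, by \cite{La}, to some
$\pi_h\in\mathcal A_{h+1}$ with $r(\pi_h)\geq2$. At primes of good reduction,
\[
\lambda_{\pi_h}(\pp)=X_h(\theta_\pp),\qquad
X_h(\theta)=\frac{\sin(h+1)\theta}{\sin\theta}.
\]

Put $M=\lfloor q^{1/36}/(70d)\rfloor$. If $M<2$ the theorem is trivial, so
assume that $M\geq2$. If $V$ is defined by $P_1=\dots=P_e=0$, then
\[
1_V(f)=q^{-e}\sum_{y\in\F_q^e}\psi\bigl(y_1P_1(f)+\dots+y_eP_e(f)\bigr).
\]
This is an average of polynomial phases of degree at most $d$. Since
$(70Md)^3\leq q^{1/12}$, Theorem \ref{main} gives
\begin{equation}\label{weyl}
\sum_{\pp\in\cP_V}X_h(\theta_\pp)\ll_{A,d}q^{11n/12}\qquad(1\leq h<M).
\end{equation}

The Beurling--Selberg construction (see \cite[\S3]{RT}) provides functions
$F^\pm=\sum_{0\leq h<M}a_h^\pm X_h$ with $F^-\leq1_I\leq F^+$ and
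\[
a_0^\pm=\mu_{ST}(I)+O(1/M),\qquad a_h^\pm=O(1).
\]
We sum these inequalities over $\cP_V$ and apply \eqref{weyl}. As
$1/M\ll dq^{-1/36}$, the theorem follows.
\end{proof}

\end{document}
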